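\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde O}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\title{Reweighted Least Squares for $p$-norm Regression\\ with a Cube-Root Dependence on $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Algorithms for $\ell_p$-regression with an $m\times n$ matrix are compared by the number of weighted least squares problems they solve. Let $\theta=\frac{p-2}{3p-2}$. The best known high-accuracy bounds are $\Ot(p\,m^\theta\log\frac1\eps)$ and $\poly(p)\,n^\theta\polylog\frac m\eps$. We show that $\Ot(p^{1/3}n^\theta\log\frac1\eps)$ solves suffice. As a consequence, $(1+\eps)$-approximate $\ell_\infty$-regression takes $\Ot(n^{1/3}\eps^{-1/3})$ solves, where the best known bound was $\Ot(n^{1/3}\eps^{-2/3})$. We also show that for every fixed $p>2$, $O(m^\theta\log^{1-\theta}\frac m\eps+\log\frac m\eps)$ solves suffice, so that the leading term is sublinear in the number of bits of accuracy.
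\end{abstract}

\section{Introduction}

Given $A\in\R^{m\times n}$, $b\in\R^m$ and $p>2$, the $\ell_p$-regression problem is
\begin{equation}\label{eq:reg}
\min_{x:\,Cx=d}\ \norm{Ax-b}_p^p ,
\end{equation}
where the constraints $Cx=d$ may be absent. A feasible $x$ is \emph{$(1+\eps)$-approximate} if its value is within a factor $1+\eps$ of the minimum. Large exponents are of particular interest. In semi-supervised learning with the graph $p$-Laplacian, $p$ has to exceed the dimension of the data \cite{ECR16}, and at $p\approx\eps^{-1}\log m$ the problem contains approximate $\ell_\infty$-regression. Throughout, $0<\eps\le1$,
\[
\theta=\frac{p-2}{3p-2},\qquad L=\ln\frac{mp}{\eps},
\]
and $\Ot$ hides a fixed power of $\log(mpL)$. It hides no power of $p$ or of $L$.

\paragraph{IRLS Algorithms.}
Iteratively reweighted least squares (IRLS) methods reduce \eqref{eq:reg} to a sequence of least squares problems with diagonal weights, which we call \emph{solves}. Adil, Peng and Sachdeva \cite{APS19} proved that their method $p$-IRLS needs $O(p^{3.5}m^{\frac{p-2}{2p-2}}\log\frac m\eps)$ solves. Other methods achieve the smaller exponent $\theta$, with a factor linear in $p$ \cite{AKPS24}. This beats the $\Ot(\sqrt m\,L)$ solves of interior point methods only up to $p\approx m^{1/6}$. All of these bounds multiply a power of the dimension by at least $\log\frac1\eps$.

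\paragraph{Our Contributions.}
We improve the dependence on $p$ and on $\eps$ (Theorem~\ref{thm:main}). Below, $N=m$ for our deterministic algorithms and $N=n$ for their randomized versions.

First, $\Ot(p^{1/3}N^\theta L)$ solves suffice. For $p=m^c$ the deterministic bound is $\Ot(m^{(1+c)/3}L)$. For every $0<c<\frac12$ this is polynomially smaller than both the bound of \cite{AKPS24} and the interior point bound. It follows that $\ell_\infty$-regression takes $\Ot((N/\eps)^{1/3})$ solves and $\ell_1$-regression takes $\Ot((m/\eps)^{1/3})$ solves (Corollary~\ref{cor}).

Second, for fixed $p$, $O(N^\theta L^{1-\theta}+L)$ solves suffice, with no hidden logarithms apart from an additive setup cost in the randomized version. This saves a factor $\min\{L,N\}^\theta$ over $N^\theta L$. We do not lower the exponent $\theta$ of the dimension when $p$ is fixed.

\subsection{Related Works and Comparison}

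\begin{center}\small
\begin{tabular}{lll}
\toprule
 & $\ell_p$, $2<p<\infty$ & $\ell_\infty$\\
\midrule
Interior point \cite{NN94,LS19} & $\Ot(\sqrt m\,L)$ & $\Ot(\sqrt n\log\frac1\eps)$\\
$p$-IRLS \cite{APS19} & $O(p^{3.5}m^{\frac{p-2}{2p-2}}\log\frac m\eps)$ & \\
Iterative refinement \cite{AKPS19,AS20,AKPS24} & $\Ot(p\,m^\theta L)$ & \\
Primal-dual IRLS \cite{EV19,ENV25} & $O(p^2m^\theta\log m\log\frac m\eps)$ & $\Ot(m^{1/3}\eps^{-2/3}+\eps^{-2})$\\
Ball acceleration \cite{CJJ20} & $\Ot(p^{14/3}m^{1/3}L^4)$ & $\Ot(m^{1/3}\eps^{-2/3})$\\
Lewis weights \cite{JLS22,MP26} & $\poly(p,L)\,n^\theta$ & $\Ot(n^{1/3}\eps^{-2/3})$\\
\midrule
This paper & $\Ot(p^{1/3}n^\theta L)$ & $\Ot(n^{1/3}\eps^{-1/3})$\\
This paper, fixed $p$ & $O(m^\theta L^{1-\theta}+L)$ & \\
\bottomrule
\end{tabular}
\end{center}
For $\ell_1$ and $\ell_\infty$, $\Ot$ hides powers of $\log\frac m\eps$. For fixed $p$ the bound of \cite{AKPS24} is $O(m^\theta L)$.

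The work closest to our first result is that of Carmon et al.\ \cite{CJJ20} and of Jambulapati, Liu and Sidford \cite{JLS22}. Carmon et al.\ minimize a function whose Hessian is stable on unit balls in $\Ot(R^{2/3})$ solves, where $R$ is the distance to the optimum. Lemma~\ref{lem:acc} is a version of their theorem. Our proof of it uses the accelerated proximal method \cite{Gul92,MS13} with a preset schedule, an idea of Kovalev and Gasnikov \cite{KG22}. What we add is a sequence of norms and objectives for which $R$ is about $\sqrt{pN}$, as opposed to $p\sqrt N$. It comes from the method of centers and the classical inequality for slacks at an analytic center \cite{Son86,Ren88}. Barriers have been used to pass below $\sqrt m$ iterations for flows with small capacities \cite{Mad13,KLS20}, by arguments specific to graphs. Weighting a barrier by leverage scores is the idea behind \cite{LS19}. Our rule for the weights combines doubling \cite{Cla95} with averaging \cite{CCLY19}.

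Our second algorithm shrinks a quadratic smoothing of $|z|^p$, as in the homotopy of Bubeck et al.\ \cite{BCLL18} and the padding of $p$-IRLS. Its inner routine adapts the width reduction of \cite{CKM11,AKPS19,JLS22}. The new ingredient is an amortization over all scales of smoothing (Lemma~\ref{lem:amort}).

\section{Preliminaries}

We work with residuals. Let $\U=\{Ax-b:Cx=d\}$, which we assume is nonempty, and $V=\{Ax:Cx=0\}$. Let $f(u)=f_p(u)=\norm u_p^p$, with minimizer $u^\star$ and minimum $f^\star=f_p^\star$ on $\U$. We use $n$ only as an upper bound on $\dim V$, so we may assume $1\le n\le m$. We also assume $m\ge2$ and $f^\star>0$, since otherwise least squares gives the optimum. Scalar operations act on vectors coordinatewise. We write $\norm\Delta_w^2=\sum_iw_i\Delta_i^2$, and $\diam_w$ for diameter in this norm.

\begin{definition}[Solve]
Given $w\in\R^m_{>0}$ and $y\in\R^m$, a solve returns $\arg\min_{\Delta\in V}\norm{\Delta-y}_w$.
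\end{definition}

Without constraints this is one linear system in $A^\top\mathrm{diag}(w)A$. Taking $y=g/w$ represents the functional $g^\top\Delta$ on $V$ in the $w$-inner product. Rescaling that vector minimizes $\norm\Delta_w$ for a prescribed value of $g^\top\Delta$, which is the step of $p$-IRLS. Arithmetic and solves are exact. Our algorithms make $O(m)$ further scalar operations per solve, and a preimage $x$ of each residual can be carried along.

\begin{lemma}[{\cite[Lemma B.1]{APS19}}]\label{lem:breg}
For $p\ge2$ and $z,\delta\in\R$,
\[
\tfrac p8|z|^{p-2}\delta^2+2^{-p-1}|\delta|^p\le|z+\delta|^p-|z|^p-p|z|^{p-2}z\delta\le2p^2|z|^{p-2}\delta^2+p^p|\delta|^p .
\]
\end{lemma}

\begin{definition}[Leverage Scores]
For $M\in\R^m_{>0}$, let $\ell(M)$ be the diagonal of the orthogonal projection $\Pi$ onto $\{M^{1/2}\Delta:\Delta\in V\}$.
\end{definition}

Thus $\ell_i\le1$, $\sum_i\ell_i\le n$, and $M_i\Delta_i^2\le\ell_i\norm\Delta_M^2$ for $\Delta\in V$. For a standard Gaussian $\xi$, the vector $\Pi\xi$ costs one solve and has coordinate variances $\ell_i$. So $O(\log\frac m\delta)$ solves give an estimate with $\ell\le\tilde\ell\le2\ell$, except with probability $\delta$ \cite{SS11}. We take $\delta=1/\poly(mpL)$ and assume from now on that all estimates succeed. This is our only use of randomness, including in the next result, whose algorithm accesses $V$ only through such estimates.

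\begin{lemma}[{\cite[Lemmas 2.5 and 2.6]{JLS22}}]\label{lem:lewis}
For $p\ge2$, polylogarithmically many solves find, with high probability, $\tau\ge0$ with $\norm\tau_1\le2n$ and $\norm\Delta_p^2\le\sum_i\tau_i^{1-2/p}\Delta_i^2$ for all $\Delta\in V$.
\end{lemma}

\section{Algorithm and Analysis}\label{sec:alg}

\paragraph{Large exponents.}
Let $\Lambda=\ln(100mp)$, and call $p$ \emph{large} if $p\ge10\Lambda$. The large exponents form a ray $[p_0,\infty)$ with $98<p_0=O(\log m)$. Algorithm~\ref{alg:bar} handles them by maintaining a point together with a norm.

\begin{definition}[State]
For $G>0$ put $t=G^{1/p}$, $K_G=\{v\in\U:f(v)\le f^\star+2G\}$ and $s_G(z)=(t-|z|)_++5t/p$. A triple $(u,M,G)$ with $u\in\U$ and $M\in\R_{>0}^m$ is a \emph{state of radius $R$} if
\begin{itemize}
\item[(S1)] $f(u)\le f^\star+G$,
\item[(S2)] $|\Delta_i|\le s_G(u_i)\norm\Delta_M$ for all $\Delta\in V$ and all $i$,
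\item[(S3)] $\diam_MK_G\le R$.
\end{itemize}
\end{definition}

A \emph{stage} halves $G$. Dividing $\U$ by $t$ and multiplying $M$ by $t^2$, we describe it for $G=1$. Put
\[
s_i=s_1(u_i)\in[5/p,\,2],\qquad h_i=|u_i|+s_i=\max\{|u_i|,1\}+5/p,\qquad I_i=\{z:|z|\le h_i-s_i/8\}.
\]
Given $\tau\in\R^m_{>0}$, let $\mu=1/(16\Lambda\norm\tau_1)$. For $z\in I_i$ define a barrier, a wall and a loss:
\begin{gather*}
B_i(z)=-\ln(h_i-z)-\ln(h_i+z),\qquad
W_i(z)=e^{-\Lambda}(z-u_i)^2+\sum_\pm e^{\Lambda(3-16(h_i\pm z)/s_i)},\\
\phi_i(z)=|z|^p+\mu\tau_iB_i(z)+W_i(z).
\end{gather*}
Extend $\phi_i$ to a $C^2$ function on $\R$ whose second derivative is constant on each side of $I_i$, and let $\Phi_\tau(v)=\sum_i\phi_i(v_i)$.

The wall stops each slack $h_i-|v_i|$ from falling below a constant fraction of $s_i$. This makes $\phi_i''$ stable at scale $s_i/\Lambda$, which can be much larger than $1/p$. The barrier prepares the next norm. Measured in units of the slacks at the minimizer of $\Phi_\tau$, the displacements that matter have $\tau$-weighted $\ell_1$ norm $\Ot(N)$ and $\ell_\infty$ norm $O(p)$. Their weighted $\ell_2$ norm is therefore $\Ot(\sqrt{pN})$.

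The deterministic version uses $J=1$ and $\tau^1=\mathbf 1$, and skips the update of $\tau$. The randomized version uses $J=1+\lceil\log_2m\rceil$ and $\tau^1=\mathbf 1/m$.

\begin{algorithm}[ht]
\caption{\textsc{Barrier-IRLS}, for large $p$}\label{alg:bar}
\begin{algorithmic}[1]
\State $q\gets$ the smallest large number among $p,p/2,p/4,\dots$
\State $(u,M,G)\gets$ the state for exponent $q$ from Lemma~\ref{lem:warm}(a)
\Loop
\State $\eta\gets\eps$ if $q=p$, and $\eta\gets1$ otherwise
\While{$G>\frac\eta{1+\eta}f_q(u)$} $(u,M,G)\gets\textsc{Stage}(u,M,G)$, run with exponent $q$
\EndWhile
\If{$q=p$} \Return $u$
\EndIf
\State $(M,G,q)\gets(4M,\ f_q(u)^2,\ 2q)$
\EndLoop
\Procedure{Stage}{$u,M,G$}\Comment{in units where $G=1$}
\For{$j=1,\dots,J$}
\State $c^j\gets$ the approximate minimizer of $\Phi_{\tau^j}$ on $\U$ from Lemma~\ref{lem:center}
\State $M^j\gets\tau^j/(h-|c^j|)^2$; \quad $\tau^{j+1}\gets\tau^j+\tilde\ell(M^j)$
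\EndFor
\State\Return $\big(\frac1J\sum_jc^j,\ 9J^2\sum_jM^j,\ \frac12\big)$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\paragraph{Arbitrary exponents.}
Algorithm~\ref{alg:hub} uses fixed weights $\tau$. These are $\mathbf 1$ in the deterministic version, and the weights of Lemma~\ref{lem:lewis} plus $\mathbf 1/m$ in the randomized one. For this algorithm and its analysis we multiply coordinate $i$ by $\tau_i^{-1/p}$, and write $\int g=\sum_i\tau_ig_i$ and $\norm g_{L^r}=(\int|g|^r)^{1/r}$. Then
\begin{equation}\label{eq:hyper}
f(u)=\textstyle\int|u|^p,\qquad\int1\le3N,\qquad\norm\Delta_{L^p}\le\norm\Delta_{L^2}\quad(\Delta\in V).
\end{equation}
Let $H_t$ be the Huber function with $H_t(0)=H_t'(0)=0$ and $H_t''(z)=pt^{p-2}\mathbf 1_{|z|\le t}$. Let $F_t(u)=\int(|u|^p+H_t(u))$, with minimum $F_t^\star$ on $\U$. Each \emph{phase} halves $t^p$ and then reduces $F_t(u)-F_t^\star$ to $p\Gamma t^p$, by steps that cost $O(\Gamma^\theta)$ solves. A worst-case bound for each phase would force $\Gamma\approx N$. However, coordinate $i$ matters only in the phases with $t\approx|u_i^\star|$, and this allows a smaller $\Gamma$.

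\begin{algorithm}[ht]
\caption{\textsc{Huber-IRLS}, for any $p>2$}\label{alg:hub}
\begin{algorithmic}[1]
\State $u\gets\arg\min_\U\norm\cdot_2$ if $p\le4$; otherwise the output for exponent $p/2$ and $\eps=1$
\State $t_0\gets f(u)^{1/p}$; \quad $\Gamma\gets1+N\min\{1,\frac{p^2}{(p-2)L}\}$
\For{$k=0,\dots,\lceil\log_2(208pm^2/\eps)\rceil$}
\State $t=t_k\gets2^{-k/p}t_0$
\State replace $u$ by $\textsc{Step}(u,t)$ for as long as this lowers $F_t$ by at least $2^{-16}\Gamma t^p/p$
\EndFor
\State\Return $u$
\Procedure{Step}{$u,t$}\Comment{in units where $t=1$}
\State $g\gets p|u|^{p-2}u+H_1'(u)$; \ $r\gets1+|u|^{p-2}$; \ $T\gets\lceil\Gamma^\theta\rceil$; \ $\beta,\rho,\bar\Delta\gets0$
\For{at most $2T$ rounds, until $T$ rounds are accepted}
\State $\Delta\gets\arg\min\{\int(r+\beta+\rho^{p-2})\Delta^2:\Delta\in V,\ \int g\Delta=-p\Gamma/6\}$ (return $u$ if infeasible)
\If{$\norm\Delta_{L^p}^2>8\Gamma/T$} $\beta\gets\beta+(|\Delta|/\norm\Delta_{L^p})^{p-2}$\Comment{boost}
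\Else\ $\rho\gets\rho+|\Delta|/(8pT)$; \ $\bar\Delta\gets\bar\Delta+\Delta/T$\Comment{accept}
\EndIf
\EndFor
\State\Return $u+2^{-12}p^{-2}\bar\Delta$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
Let $p>2$ and $0<\eps\le1$. A $(1+\eps)$-approximate solution of \eqref{eq:reg} can be computed within either of the following numbers of solves:
\[
\text{(a)}\quad\Ot\big(p^{1/3}N^{\theta}L\big),\qquad\qquad
\text{(b)}\quad O\Big(p^2L\,\big(1+N\min\{1,p/L\}\big)^{\theta}\Big).
\]
Both bounds hold deterministically with $N=m$. They hold with high probability with $N=n$, after adding $\polylog(mp)$ solves to (b).
\end{theorem}

\begin{corollary}\label{cor}
A feasible $x$ with $\norm{Ax-b}_q$ within a factor $1+\eps$ of optimal can be computed in $\Ot((N/\eps)^{1/3})$ solves if $q=\infty$, and in $\Ot((m/\eps)^{1/3})$ solves if $q=1$. If $1<q<2$, then $\Ot(p^{1/3}m^\theta L)$ solves suffice, where $p=q/(q-1)$.
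\end{corollary}

\subsection{Convergence Analysis}

We state the lemmas here. They are proved in Appendix~\ref{app:proofs}, and the corollary in Appendix~\ref{app:cor}. The first lemma is the accelerated solver.

\begin{lemma}[Acceleration]\label{lem:acc}
Let $\Phi(v)=\sum_i\phi_i(v_i)$ with $\phi_i\in C^2(\R)$ and $\phi_i''>0$. Let $w\in\R^m_{>0}$, $u\in\U$ and $P\ge R\ge2$. Suppose that for all $v,v'\in\U$, $\Delta\in V$ and $i$,
\[
\phi_i''(v_i')\le e^{\norm{v-v'}_w}\phi_i''(v_i),\qquad\textstyle\sum_i\phi_i''(v_i)\Delta_i^2\le P\norm\Delta_w^2 .
\]
Suppose also that $\diam_w\{v\in\U:\Phi(v)\le\Phi(u)\}\le R$ and $\Phi(u)\le\Phi^\star+2$, where $\Phi^\star=\min_\U\Phi$. Then $O(R^{2/3}\log^3P)$ solves find $c\in\U$ with $\Phi(c)\le\min\{\Phi(u),\Phi^\star+P^{-4}\}$.
\end{lemma}

The next lemma is the main step. Its diameter bound does not depend on the incoming radius $R$, so losses do not accumulate from stage to stage. All radii below are explicit and hence known to the algorithm.

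\begin{lemma}[Centering]\label{lem:center}
Let $p$ be large, let $(u,M,1)$ be a state of radius $R$ with $1\le R\le\poly(mp)$, and let $\tau\in\R^m_{>0}$. Then $\Ot(R^{2/3})$ solves find $c\in\U$ with $|c|<h$,
\[
f(c)\le f^\star+\tfrac12,\qquad\text{and}\qquad\diam_{\tau/(h-|c|)^2}K_1\le50\sqrt{p\Lambda\norm\tau_1}.
\]
\end{lemma}

\begin{lemma}[Invariant]\label{lem:inv}
Let $p$ be large. Given a state $(u,M,G)$ of radius $R$ with $1\le R\le\poly(mp)$, \textsc{Stage} makes $\Ot(R^{2/3})$ solves and returns a state $(u^+,M^+,G/2)$ of radius $250J^2\sqrt{p\Lambda N}$.
\end{lemma}

Starting at exponent $p$ from the least squares point could take $p\log m$ stages. We avoid this by the usual doubling of the exponent (see \cite{AKPS24}), which here must carry the norm as well.

\begin{lemma}[Warm Start]\label{lem:warm}
Let $q$ be large.
\begin{itemize}
\item[(a)] $\Ot(1)$ solves find a state for exponent $q$ of radius $6qJ\sqrt N$, with $G=f_q(u)\le m^{q/2}f_q^\star$.
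\item[(b)] Let $(u,M,G)$ be a state of radius $R$ for exponent $q$, with $f_q^\star/4\le G\le f_q(u)/2$. Put $G'=f_q(u)^2$. Then $(u,4M,G')$ is a state of radius $12R\ln(4m)$ for exponent $2q$, and $f_{2q}(u)\le G'\le4mf^\star_{2q}$.
\end{itemize}
\end{lemma}

The last two lemmas concern Algorithm~\ref{alg:hub}.

\begin{lemma}[Progress]\label{lem:step}
If $F_t(u)>F_t^\star+p\Gamma t^p$, then $\textsc{Step}(u,t)$ lowers $F_t$ by at least $2^{-16}\Gamma t^p/p$.
\end{lemma}

\begin{lemma}[Amortization]\label{lem:amort}
Let $\nu_k=\int\min\{(|u^\star|/t_k)^2,(t_k/|u^\star|)^{p-2}\}$. Then $\nu_k\le3N$ and $\sum_k\nu_k\le3Np^2/(p-2)$. If $u\in\U$ satisfies $F_{t_k}(u)\le F^\star_{t_k}+p\Gamma t_k^p$, then
\[
f(u)-f^\star\le2pt_k^p(\Gamma+8\nu_k),\qquad
F_{t_{k+1}}(u)-F^\star_{t_{k+1}}\le pt_{k+1}^p(12\Gamma+96\nu_k+16\nu_{k+1}).
\]
\end{lemma}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
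We begin with (b), using Algorithm~\ref{alg:hub}. Its starting point satisfies $t_0^p=f(u)\le4mf^\star$. For $p\le4$ this follows by comparing the $\ell_2$ and $\ell_p$ norms. For $p>4$ it follows from $f_p(u)\le f_{p/2}(u)^2\le4(f^\star_{p/2})^2\le4mf_p^\star$.

By Lemma~\ref{lem:step}, phase $k$ ends with $F_{t_k}(u)\le F_{t_k}^\star+p\Gamma t_k^p$. Since $\Gamma\le2N$, Lemma~\ref{lem:amort} then gives $f(u)-f^\star\le52pNt_k^p\le208pm^22^{-k}f^\star$. After the last phase this is at most $\eps f^\star$.

Phase $0$ starts with $F_{t_0}(u)\le t_0^p+\frac p2t_0^{p-2}\int u^2=O(pNt_0^p)$, by H\"older's inequality. Lemma~\ref{lem:amort} bounds the initial gap of every later phase. Each call to \textsc{Step} in phase $k$, except the last, gains $2^{-16}\Gamma t_k^p/p$. The total number of calls over the $O(L)$ phases is therefore
\[
O\Big(p^2\Big(L+\frac{N+\sum_k\nu_k}\Gamma\Big)\Big)=O(p^2L),
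\]
because $N+\sum_k\nu_k=O(N\min\{L,\frac{p^2}{p-2}\})=O(\Gamma L)$. Each call makes $O(\Gamma^\theta)$ solves. As $\theta\le\frac{p-2}p$, we have $(\frac p{p-2})^\theta\le e^{1/e}$, so $\Gamma^\theta=O((1+N\min\{1,p/L\})^\theta)$. Finally, $L(1+N\min\{1,p/L\})^\theta$ is nondecreasing in $p$ and in $L$. The factor $p^2$ thus makes the costs of the recursive calls a geometric series. This proves (b).

If $p$ is not large, then $p=O(\log m)$ and (a) follows from (b). Otherwise run Algorithm~\ref{alg:bar}. When the while loop for exponent $q$ ends, (S1) gives $f_q(u)\le f_q^\star+\frac\eta{1+\eta}f_q(u)$, that is, $f_q(u)\le(1+\eta)f_q^\star$. For $q=p$ this is the required guarantee.

Each while loop starts with $G\ge f_q(u)$, so it runs at least one stage. If $q<p$, the last stage began with $G>f_q(u)/2\ge f_q^\star/2$, so it ends with $G\ge f_q^\star/4$ and Lemma~\ref{lem:warm}(b) applies. The first exponent is $O(\log m)$. By Lemmas~\ref{lem:inv} and~\ref{lem:warm}, every stage therefore receives a state of radius $\Ot(\sqrt{pN})$ and costs $\Ot((pN)^{1/3})$ solves.

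A while loop has ended once $G\le\eta f_q^\star/2$. By the bounds on $G$ in Lemma~\ref{lem:warm}, there are $O(\log^2m+\log m\log p+\log\frac1\eps)=\Ot(L)$ stages in all. Lastly, $\frac13-\theta=\frac4{3(3p-2)}=O(1/\log m)$, so $N^{1/3}=O(N^\theta)$.
\end{proof}

\section{Discussion}

Reweighting by barrier slacks lowers the cost of large exponents from $p$ to $p^{1/3}$. The bound $(pm)^{1/3}$ meets the interior point bound at $p=\sqrt m$, and for $\ell_\infty$ the bound $(n/\eps)^{1/3}$ meets that of \cite{LS19} at $\eps=n^{-1/2}$. Our results are worst-case counts of solves. Both algorithms are more elaborate than $p$-IRLS, the constants and logarithms are not optimized, and we have run no experiments. We leave open whether the exponent $\theta$ can be lowered for fixed $p$.

\appendix

\section{Proofs from Section \ref{sec:alg}}\label{app:proofs}

\subsection{Proof of Lemma \ref{lem:acc}}

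In this proof, norms, inner products and gradients are those of $(V,\norm\cdot_w)$, and all points lie in $\U$. A gradient costs one solve. Let $v^\star$ minimize $\Phi$.

\paragraph{Proximal steps.}
Fix $y$ and $\lambda\ge P^{-5}$, with $\norm{\nabla\Phi(y)}\le8P^2$. Put $\Psi_\kappa=\Phi+\frac\kappa2\norm{\cdot-y}^2$, and call $v$ \emph{$\kappa$-good} if $\norm{\nabla\Psi_\kappa(v)}\le\kappa/8$. We show how to find a $\lambda$-good point $v^+$ in $O((1+\norm{v^+-y})\log^2P)$ solves.

The point $y$ is $\kappa$-good for $\kappa=\max\{\lambda,8\norm{\nabla\Phi(y)}\}$. Given a $\kappa$-good $v$ with $\kappa>\lambda$, set
\[
\kappa'=\max\Big\{\lambda,\ \kappa-\frac{\kappa}{8(1+\norm{v-y})}\Big\}.
\]
Then $\norm{\nabla\Psi_{\kappa'}(v)}\le\kappa/4\le2\kappa'/7$. By strong convexity, the set $S=\{\Psi_{\kappa'}\le\Psi_{\kappa'}(v)\}$ lies within distance $4/7$ of $v$, and the optimality gap of $v$ is at most $\kappa'$. On the unit ball around $v$, the Hessian of $\Psi_{\kappa'}$ is within a factor $e$ of the diagonal form with weights $\phi_i''(v_i)+\kappa'w_i$.

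Run gradient descent from $v$ in that form, with step size $1/e$. Each step is one solve. A step does not raise $\Psi_{\kappa'}$ as long as it stays in the ball, so it never leaves $S$. It therefore multiplies the gap by at most $1-e^{-2}$. As $\Psi_{\kappa'}$ is $(P+\kappa')$-smooth, $O(\log P)$ steps give a $\kappa'$-good point. Repeat until $\kappa=\lambda$.

A $\kappa$-good point is within $1/8$ of the minimizer of $\Psi_\kappa$, and the distance from that minimizer to $y$ is nonincreasing in $\kappa$. So every good point used has $\norm{v-y}\le\norm{v^+-y}+1/4$. Hence $\kappa$ is updated $O((1+\norm{v^+-y})\log P)$ times, as required.

\paragraph{Halving the gap.}
Suppose $\Phi(v_0)\le\min\{\Phi(u),\Phi^\star+E\}$ with $P^{-4}\le E\le2$. Set $\alpha=R^{-2/3}$, $\lambda=2E\alpha$ and $z_0=v_0$. For $0\le k<\lceil8/\alpha\rceil$, let $v_{k+1}$ be a $\lambda$-good point for $y_k=(1-\alpha)v_k+\alpha z_k$, and put
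\[
g_k=\nabla\Phi(v_{k+1}),\qquad z_{k+1}=z_k-g_k/(\lambda\alpha).
\]
Write $E_k=\Phi(v_k)-\Phi^\star$, $\delta_k=\norm{v_{k+1}-y_k}$ and $Z_k=\frac{\lambda\alpha^2}2\norm{z_k-v^\star}^2=E\norm{z_k-v^\star}^2/R^2$. By convexity,
\begin{align*}
E_{k+1}-(1-\alpha)E_k&\le\ip{g_k,v_{k+1}-y_k}+\alpha\ip{g_k,z_k-v^\star}\\
&=\frac{\norm{g_k+\lambda(v_{k+1}-y_k)}^2}{2\lambda}-\frac\lambda2\delta_k^2+Z_k-Z_{k+1}.
\end{align*}
The first term is at most $\lambda/128$, there are at most $9/\alpha$ steps, and $E_0,Z_0\le E$. Summing gives, for every $j\le\lceil8/\alpha\rceil$,
\[
\alpha\sum_{k=1}^jE_k+\frac\lambda2\sum_{k<j}\delta_k^2+Z_j\le3E .
\]
So some $E_k$ is at most $3E/8$. Also $\sum\delta_k^2\le3/\alpha$, whence $\sum\delta_k\le6/\alpha$, and $\norm{z_j-v^\star}\le2R$. By induction, $\norm{y_k-v^\star}\le2R+\sum_{l<k}\delta_l\le8R$. Thus $\norm{\nabla\Phi(y_k)}\le8P^2$, as the proximal steps require. Together they cost $O(\sum_k(1+\delta_k)\log^2P)=O(R^{2/3}\log^2P)$ solves.

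We restart from the best $v_k$, $k\ge0$, with $E/2$ in place of $E$. Beginning with $v_0=u$ and $E=2$, we need $O(\log P)$ restarts.\qed

\subsection{Proof of Lemma \ref{lem:center}}

Write $K=K_1$. We first locate this set.

\begin{lemma}\label{lem:level}
Let $p$ be large and $u,v\in K$. Then for all $i$,
\[
\text{(a)}\ \ |v_i|\le\max\{|u_i|,1\}+5/p,\qquad\text{(b)}\ \ |u_i-v_i|\le3 .
\]
Moreover, (c) the weights $\omega=(|u|^{p-2}-e^5)_+$ satisfy $\diam_\omega K\le10$.
\end{lemma}

\begin{proof}
For reals $a\le a'$,
\[
\frac{|a|^p+|a'|^p}2-\Big|\frac{a+a'}2\Big|^p=\frac12\int_a^{a'}\min\{z-a,a'-z\}\,p(p-1)|z|^{p-2}\,dz .
\]
These nonnegative quantities, summed over the pairs $\{u_i,v_i\}$, total at most $2$ because $f(\frac{u+v}2)\ge f^\star$. If (a) fails, say with $v_i>0$, then the interval $[v_i-5/p,v_i]$ alone contributes at least $\frac18p(p-1)(5/p)^2>2$. This proves (a).

If $u_i$ and $v_i$ have the same sign, (a) applied in both directions gives $|u_i-v_i|\le1+5/p$. Otherwise the convex set $K$ has a point whose $i$th coordinate is $0$, and (a) gives $|u_i|,|v_i|\le1+5/p$. This proves (b).

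By (a), $|u_i|^{p-2}\le e^5\max\{|u_i^\star|^{p-2},1\}$, so $\omega\le e^5|u^\star|^{p-2}$. The gradient of $f$ at $u^\star$ is orthogonal to $V$, so Lemma~\ref{lem:breg} gives $\norm{v-u^\star}_\omega^2\le16e^5/p\le25$ for all $v\in K$.
\end{proof}

Let $I=\prod_iI_i$, $W(v)=\sum_iW_i(v_i)$ and $\Phi=\Phi_\tau$. For $v\in K$ put $\bar v=\frac14u+\frac34v\in K$, and note that $\bar u=u$. By Lemma~\ref{lem:level}(a) and (b),
\begin{equation}\label{eq:wall}
|\bar v_i|\le h_i-s_i/4,\qquad W(\bar v)\le11me^{-\Lambda}\le\tfrac1{100}.
\end{equation}
On $K\cap I$, each $B_i$ varies by at most $2\ln(1+24/s_i)\le2\Lambda$. Hence
\begin{equation}\label{eq:var}
\textstyle\mu\sum_i\tau_iB_i(v_i)\ \text{ varies by at most $\frac18$ on }K\cap I.
\end{equation}

\paragraph{The sublevel set.}
We claim that every $v\in\U$ with $\Phi(v)\le\Phi(u)$ lies in $K\cap I$. If not, let $v'$ be the last point of $K\cap I$ on the segment from $u$ to $v$. Either $f(v')=f^\star+2$, or some $|v_i'|$ equals $h_i-s_i/8$ and then $W(v')\ge e^\Lambda$. In both cases $f(v')+W(v')\ge f^\star+2$. But $\Phi(v')\le\Phi(u)$ by convexity, so \eqref{eq:wall} and \eqref{eq:var} give $f(v')+W(v')\le f^\star+1+\frac1{100}+\frac18$, a contradiction. The same two bounds now give $\Phi(u)\le\Phi^\star+2$.

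\paragraph{Stability of the Hessian.}
On $I_i$ we have $|B_i'''|\le16B_i''/s_i$, $|W_i'''|\le16\Lambda W_i''/s_i$ and $W_i''\ge2e^{-\Lambda}$. For $\psi(z)=|z|^p$ and $z\in I_i$ there are two cases.
\begin{itemize}
\item If $|z|\le1-5\Lambda/p$, then $|\psi'''(z)|\le p^3e^{-4\Lambda}\le e^{-\Lambda}\le W_i''(z)/s_i$.
\item If $|z|>1-5\Lambda/p\ge\frac12$, then $|\psi'''(z)|\le2p\,\psi''(z)$. In this case $s_i\le80\Lambda/p$. Indeed, either $|u_i|\ge1$ and $s_i=5/p$, or $h_i=1+5/p$ and $s_i/8\le h_i-|z|\le10\Lambda/p$.
\end{itemize}
So $\ln\phi_i''$ is $(160\Lambda/s_i)$-Lipschitz on $I_i$, and therefore on $\R$.

Take $w=(160\Lambda)^2M+\omega$. By (S2), the first hypothesis of Lemma~\ref{lem:acc} holds. By (S3) and Lemma~\ref{lem:level}(c), $\diam_wK\le R':=160\Lambda R+10$. On $I_i$,
\[
\psi''\le p^2e^5(\omega_i+e^5),\qquad\mu\tau_iB_i''\le128/s_i^2,\qquad W_i''\le2+2e^\Lambda(16\Lambda/s_i)^2 .
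\]
Also $\norm\Delta_2^2\le4m\norm\Delta_M^2$ on $V$, by (S2). So the second hypothesis holds for some $P=\poly(mp)$, which we take to be at least $R'$. Lemma~\ref{lem:acc} now returns, in $\Ot(R^{2/3})$ solves, a point $c\in K\cap I$ with $\Phi(c)\le\Phi^\star+P^{-4}$.

\paragraph{The objective value.}
Compare $c$ with $\bar v$ for $v=u^\star$. By \eqref{eq:wall} and \eqref{eq:var},
\[
f(c)\le f^\star+\tfrac14+\tfrac1{100}+\tfrac18+P^{-4}\le f^\star+\tfrac12 .
\]

\paragraph{The new norm.}
By smoothness, the gradient of $\Phi$ at $c$ in $(V,\norm\cdot_w)$ has norm at most $\sqrt{2P\cdot P^{-4}}\le1/R'$. For any $v\in K$, the convexity of $f$ and $W$ then gives
\[
-1\le\sum_i\phi_i'(c_i)(\bar v_i-c_i)\le f(\bar v)-f(c)+W(\bar v)+\mu\sum_i\tau_iB_i'(c_i)(\bar v_i-c_i).
\]
Hence $\sum_i\tau_iB_i'(c_i)(c_i-\bar v_i)\le4/\mu=64\Lambda\norm\tau_1$. Now
\[
B_i'(c_i)(c_i-\bar v_i)=\frac{h_i-\bar v_i}{h_i-c_i}+\frac{h_i+\bar v_i}{h_i+c_i}-2 .
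\]
Both fractions are positive, and $\zeta_i:=|c_i-\bar v_i|/(h_i-|c_i|)$ is the distance of one of them from $1$. So $\zeta_i\le B_i'(c_i)(c_i-\bar v_i)+3$. Together with Lemma~\ref{lem:level}(b) and $h_i-|c_i|\ge s_i/8$, this gives
\[
\sum_i\tau_i\zeta_i\le65\Lambda\norm\tau_1,\qquad\max_i\zeta_i\le5p,\qquad\text{and so}\qquad\sum_i\tau_i\zeta_i^2\le325\,p\Lambda\norm\tau_1 .
\]
The last sum is $\norm{c-\bar v}^2_{\tau/(h-|c|)^2}$. Since $v-v'=\frac43(\bar v-\bar v')$, the diameter of $K$ in this norm is at most $\frac83\sqrt{325\,p\Lambda\norm\tau_1}\le50\sqrt{p\Lambda\norm\tau_1}$.\qed

\subsection{Proof of Lemma \ref{lem:inv}}

For any positive weights $M^1,\dots,M^J$, the rule $\tau^{j+1}=\tau^j+\tilde\ell(M^j)$ ensures that
\begin{equation}\label{eq:cover}
\norm{\tau^j}_1\le2NJ\ \text{ for all }j\le J,\qquad\text{and each $i$ has some $j\le J$ with }\ell_i(M^j)\le\tau_i^j .
\end{equation}
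This is immediate in the deterministic version. In the randomized version, each update adds at most $2n$ to $\norm\tau_1$. If the second claim failed for $i$, then $\tau_i$ would at least double at each update. That gives $\tau_i^J\ge2^{J-1}/m\ge1\ge\ell_i(M^J)$, a contradiction.

Take $G=1$. Lemma~\ref{lem:center} gives the cost of the stage, and it gives (S1) by convexity. Since $K_{1/2}\subseteq K_1$, it also gives
\[
(\diam_{M^+}K_{1/2})^2\le9J^2\cdot J\cdot2500\,p\Lambda\cdot2NJ\le250^2J^4p\Lambda N ,
\]
which is (S3).

For (S2), fix $i$ and take $j$ from \eqref{eq:cover}. All the slacks $h_i-|c_i^l|$ are positive, and their average is at most $h_i-|u_i^+|$. So for $\Delta\in V$,
\[
|\Delta_i|\le(h_i-|c_i^j|)\norm\Delta_{M^j}\le J(h_i-|u_i^+|)\norm\Delta_{M^j}\le\tfrac13(h_i-|u_i^+|)\norm\Delta_{M^+}.
\]
Lemma~\ref{lem:level}(a) gives $h_i\le\max\{|u_i^+|,1\}+10/p$. As $2^{-1/p}\ge1-1/p$, we conclude that
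\[
h_i-|u_i^+|\le(2^{-1/p}-|u_i^+|)_++11/p\le3s_{1/2}(u_i^+).
\]
This proves (S2).\qed

\subsection{Proof of Lemma \ref{lem:warm}}

(a) Let $u$ be the least squares point, $G=f_q(u)\le m^{q/2}f_q^\star$ and $t=G^{1/q}$. Then (S1) holds. Run the rule for $\tau$ with $M^j=\tau^j$, and let $M^0=\sum_{j\le J}\tau^j$. By \eqref{eq:cover}, $\norm\Delta_\infty\le\norm\Delta_{M^0}$ on $V$, and $\norm{M^0}_1\le2NJ^2$. So $M=(q/t)^2M^0$ satisfies (S2). Every $v\in K_G$ has $\norm v_\infty\le3^{1/q}t\le2t$. Hence $\diam_MK_G\le4qJ\sqrt{2N}\le6qJ\sqrt N$.

(b) From (S1) and $G\le f_q(u)/2$ we get $f_q(u)\le2f_q^\star$. Since $f_{2q}\le f_q^2\le mf_{2q}$ pointwise, $f_{2q}(u)\le G'\le4mf_{2q}^\star$. This includes (S1). The new value of $t$ is $\norm u_q\ge G^{1/q}$, so each new slack is at least half the old one. This gives (S2) for $4M$.

For (S3), let $v$ lie in the new level set. Then $f_{2q}(v)\le3G'$, so $f_q(v)\le\sqrt{3m}\,f_q(u)\le4mf_q^\star$. Let $u_q^\star$ minimize $f_q$. As $q\ge\ln(4m)$, we get $\norm v_q\le(1+2\ln(4m)/q)\norm{u_q^\star}_q$. Put $v'=u_q^\star+(v-u_q^\star)/(6\ln(4m))$. By convexity of the norm,
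\[
f_q(v')\le\big(1+\tfrac1{3q}\big)^qf_q^\star\le\tfrac32f_q^\star\le f_q^\star+2G .
\]
Thus $v'$ lies in the old level set. The new level set therefore has $M$-diameter at most $6R\ln(4m)$, and its $4M$-diameter is at most twice that.\qed

\subsection{Proof of Lemma \ref{lem:step}}

Let $D_t(v,u)$ be the Bregman divergence of $F_t$, that is, $F_t(v)$ minus the linearization of $F_t$ at $u$. The second derivative of $|z|^p+H_t(z)$ lies between $\frac12$ and $1$ times $p(p-1)|z|^{p-2}+pt^{p-2}$. Consequently
\begin{equation}\label{eq:mono}
D_{t'}\le2D_t\qquad(t'\le t),
\end{equation}
and Lemma~\ref{lem:breg} gives, with $r=t^{p-2}+|u|^{p-2}$,
\begin{equation}\label{eq:D}
\frac p{16}\int r\Delta^2+2^{-p-2}\int|\Delta|^p\le D_t(u+\Delta,u)\le2p^2\int r\Delta^2+p^p\int|\Delta|^p .
\end{equation}

Scale so that $t=1$. The gap of $u$ exceeds $p\Gamma$, so by convexity some point $u+\Delta^0$ between $u$ and the minimizer of $F_1$ has $\int g\Delta^0=-p\Gamma$. Its value is at most $F_1(u)$, so $D_1(u+\Delta^0,u)\le p\Gamma$. By \eqref{eq:D} and $4p\le3^p$, the vector $\Delta^\star=\Delta^0/6$ is feasible in \textsc{Step} and satisfies
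\[
\textstyle\int r(\Delta^\star)^2\le\Gamma,\qquad\int|\Delta^\star|^p\le\Gamma .
\]

Let $\mathcal E$ be the optimal value of the least squares problem with the current weights $w=r+\beta+\rho^{p-2}$. It never decreases. We show by induction that there are fewer than $T$ boosts, and that each accepted round raises $\int\rho^p$ by at most $\Gamma/T$. In particular $\int\rho^p\le\Gamma$ throughout.

Each increment $\beta'$ of $\beta$ has $\norm{\beta'}_{L^{p/(p-2)}}=1$. Testing with $\Delta^\star$ and using H\"older's inequality, $\mathcal E\le2\Gamma+j\Gamma^{2/p}$ after $j$ boosts. Since $T-1\le\Gamma^\theta\le\Gamma^{1-2/p}$, this is at most $3\Gamma$ for $j<T$, and at most $4\Gamma$ for $j=T$.

\emph{Boosts.} Let $\Delta+\delta$ be any feasible vector. By \eqref{eq:hyper} and $w\ge1$, we have $\int\beta'\delta^2\le\norm\delta_{L^p}^2\le\int w\delta^2$. By the optimality of $\Delta$,
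\[
\int(w+\beta')(\Delta+\delta)^2=\mathcal E+\int w\delta^2+\int\beta'(\Delta+\delta)^2\ge\mathcal E+\frac12\int\beta'\Delta^2=\mathcal E+\frac12\norm\Delta_{L^p}^2 .
\]
So a boost raises $\mathcal E$ by more than $4\Gamma/T$, and a $T$th boost is impossible.

\emph{Accepted rounds.} Here $\int\rho^{p-2}\Delta^2\le\mathcal E\le3\Gamma$. By Lemma~\ref{lem:breg} and the Cauchy--Schwarz inequality, $\int\rho^p$ grows by at most
\[
\frac{\int\rho^{p-1}|\Delta|}{8T}+\frac{\int\rho^{p-2}\Delta^2}{32T^2}+\Big(\frac{\norm\Delta_{L^p}}{8T}\Big)^p\le\frac{\sqrt3\,\Gamma}{8T}+\frac{3\Gamma}{32T^2}+\Big(\frac\Gamma{8T^3}\Big)^{p/2}\le\frac\Gamma T .
\]
The last step uses $T^{3p-2}\ge\Gamma^{p-2}$. This completes the induction.

Hence $T$ rounds are accepted. By convexity $\int r\bar\Delta^2\le3\Gamma$, and $|\bar\Delta|\le8p\rho$ gives $\int|\bar\Delta|^p\le(8p)^p\Gamma$. With $a=2^{-12}$, inequality \eqref{eq:D} yields
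\[
F_1(u+ap^{-2}\bar\Delta)-F_1(u)\le\Gamma\Big(-\frac a{6p}+\frac{6a^2}{p^2}+(8a)^p\Big)\le-\frac{a\Gamma}{12p}\le-\frac{2^{-16}\Gamma}p ,
\]
since each of the two positive terms is at most $a/(24p)$.\qed

\subsection{Proof of Lemma \ref{lem:amort}}

The integrand of $\nu_k$ is at most $1$, so $\nu_k\le3N$. Fix a coordinate $i$ and sum over $k$. The terms with $t_k\ge|u_i^\star|$ form a geometric series with ratio $2^{-2/p}$, and the others form one with ratio $2^{-(p-2)/p}$. As $1-2^{-x}\ge x/2$ on $[0,1]$, the total is at most $p+\frac{2p}{p-2}=\frac{p^2}{p-2}$. This bounds $\sum_k\nu_k$.

For $v\in\U$ write $D_k(v)=D_{t_k}(v,u^\star)$. Since $u^\star$ minimizes $f$ on $\U$,
\[
F_{t_k}(v)-F_{t_k}(u^\star)=D_k(v)+\int H_{t_k}'(u^\star)(v-u^\star).
\]
We have $|H_t'(z)|=pt^{p-2}\min\{|z|,t\}$. With $r=t_k^{p-2}+|u^\star|^{p-2}$, Young's inequality and \eqref{eq:D} bound the absolute value of the integral by
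\[
\frac p{32}\int r(v-u^\star)^2+\frac8p\int\frac{H'_{t_k}(u^\star)^2}r\le\frac12D_k(v)+8pt_k^p\nu_k .
\]
Therefore
\begin{equation}\label{eq:sand}
\tfrac12D_k(v)-8pt_k^p\nu_k\le F_{t_k}(v)-F_{t_k}(u^\star)\le\tfrac32D_k(v)+8pt_k^p\nu_k .
\end{equation}
The hypothesis on $u$ and the left inequality give $D_k(u)\le2pt_k^p(\Gamma+8\nu_k)$. Since $H_{t_k}$ is convex, $f(u)-f^\star\le D_k(u)$, which is the first claim. For the second, apply \eqref{eq:sand} with index $k+1$ to $u$ and to the minimizer of $F_{t_{k+1}}$. With \eqref{eq:mono} this gives
\[
F_{t_{k+1}}(u)-F_{t_{k+1}}^\star\le3D_k(u)+16pt_{k+1}^p\nu_{k+1},
\]
and it remains to substitute $t_k^p=2t_{k+1}^p$.\qed

\section{Regression in $\ell_\infty$ and in $\ell_q$ for $q<2$}\label{app:cor}

\begin{proof}[Proof of Corollary~\ref{cor}]
For $q=\infty$, take $p=2\ln(2m)/\eps$ and compute a $2$-approximate solution $u$ by Theorem~\ref{thm:main}(a). For all $v\in\U$,
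\[
\norm u_\infty\le\norm u_p\le(2m)^{1/p}\norm v_\infty\le(1+\eps)\norm v_\infty .
\]

For $1<q<2$ we use the standard duality. Fix $u_0\in\U$, and let $Z=V+\R u_0$ and $\mathcal Y=\{y\in V^\perp:y^\top u_0=1\}$. The direction space of $\mathcal Y$ is $Z^\perp$. The $w$-projection of a vector $y$ onto $Z^\perp$ is $y-z/w$, where $z$ is the $(1/w)$-projection of $wy$ onto $Z$, and this takes two solves on $V$. So the deterministic version of Theorem~\ref{thm:main}(a) applies to $\min_{\mathcal Y}\norm y_p^p$. Let $y$ be a $(1+\delta)$-approximate solution, with $\delta=\eps^2/(9m)$. Output the Euclidean projection onto $\U$ of $\tilde u=|y|^{p-2}y/\norm y_p^p$.

For the analysis, scale $\U$ so that the dual optimum $y^\star$ has $\norm{y^\star}_p=1$. By optimality, $v^\star=|y^\star|^{p-2}y^\star$ lies in $Z$. Since $(y^\star)^\top v^\star=1$, it lies in $\U$. It has $\norm{v^\star}_q=1$, which is optimal by H\"older's inequality. The second derivative of $|z|^p$ is at most $2p^2$ between $y_i$ and $y_i^\star$. Hence
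\[
p^2\,\big\lVert\,|y|^{p-2}y-v^\star\big\rVert_2^2\le4p^2\big(\norm y_p^p-\norm{y^\star}_p^p\big)\le4p^2\delta .
\]
As $\norm{v^\star}_2\le1$, we get $\norm{\tilde u-v^\star}_2\le3\sqrt\delta$. Projection does not increase this distance, so the output has $\ell_q$ norm at most $1+3\sqrt{m\delta}=1+\eps$.

For $\ell_1$, apply the previous case with $p=4\ln(2m)/\eps$, $q=p/(p-1)$ and accuracy $\eps/4$. Since $\norm v_q\le\norm v_1\le m^{1/p}\norm v_q$, the result is within a factor $e^{\eps/2}\le1+\eps$ of optimal.
\end{proof}

\end{document}
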